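# Non-zero entries in the character tables of symmetric groups and finite simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the character table of $S_n$ has $p(n)^{2-o(1)}$ non-zero entries, and that almost every row and column has $p(n)^{1-o(1)}$ of them. For a finite simple group of Lie type of rank $r$, we prove that the proportion of non-zero entries has exact order $r^{-2}$, uniformly in the field, and we find its asymptotics for $\mathrm{PSL}_n(q)$. Consequently a finite simple group with $k$ conjugacy classes has $k^{2-o(1)}$ non-zero entries in its character table.

## 1. Introduction

For a finite group $G$, let $k(G)$ be the number of conjugacy classes and $N(G)$ the number of non-zero entries in the character table. Put $\Sigma(G)=N(G)/k(G)^2$. Implied constants are absolute.

**Previous results.** Larsen and Miller [LM], building on [GLM], proved that $\Sigma(G)\to0$ for simple groups of Lie type of growing rank. Their theorem gives no rate and no lower bound. Nam and Puskás [NP] obtained upper bounds for reductive groups over large fields.

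Larsen and Miller asked what happens for symmetric and alternating groups. Miller and Scheinerman [MS] conjecture that the proportion of zeros for $S_n$ is asymptotic to $2/\log n$. It is known to be at least $(2+o(1))/\log n$, by Peluse and Soundararajan [PS2] and Barman and Mahatab [BM]. Non-vanishing has been harder to prove. No fixed prime detects it, since almost all entries are multiples of any given prime [PS1], and it has not been ruled out that almost all entries vanish [PS2]. To my knowledge, even the possibility $\Sigma(S_n)\le e^{-c\sqrt n}$, or equivalently $N(S_n)\le p(n)^{2-c'}$, had not been excluded.

**New results.** Our first theorem excludes this possibility, with a power saving in the exponent.

**Theorem 1.** *Fix $\varepsilon>0$. As $n\to\infty$, all but $o(p(n))$ rows and all but $o(p(n))$ columns of the character table of $S_n$ each contain at least*
$$p(n)\exp(-n^{17/36+\varepsilon})$$
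*non-zero entries. For large $n$, both $\Sigma(S_n)$ and $\Sigma(A_n)$ are at least $\exp(-n^{17/36+\varepsilon})$.*

The second theorem is the sharp form of the Larsen–Miller theorem. Rank means the rank of the ambient algebraic group.

**Theorem 2.** *There are absolute constants $c,C>0$ such that every finite simple group $G$ of Lie type of rank $r$ satisfies*
$$c\,r^{-2}\le\Sigma(G)\le C\,r^{-2}.$$
*Moreover, as $n\to\infty$, uniformly in $q$,*
$$n^2\,\Sigma(\mathrm{PSL}_n(q))=\sum_{j\ge0}\frac{N(\mathrm{GL}_j(q))}{q^{2j}}+o(1),$$
*where $\mathrm{GL}_0(q)$ is the trivial group.*

Together with the classification of finite simple groups, these give the following.

**Corollary 3.** *As $|G|\to\infty$ through finite simple groups, $N(G)=k(G)^{2-o(1)}$.*

Theorem 1 determines $\log N(S_n)$ asymptotically. It does not decide whether $\Sigma(S_n)\to0$, and that question remains open.

Theorem 1 follows from a statement about the sizes of the entries. Let $\mathcal P$ be the set of partitions of size at most $n$, and let $z_\mu$ be the centralizer order for cycle type $\mu$. Choose $\mu\in\mathcal P$ uniformly, and then choose $\lambda\vdash|\mu|$ with probability $\chi^\lambda(\mu)^2/z_\mu$. By orthogonality, $\lambda$ is also uniform on $\mathcal P$. Write $H$ for Shannon entropy.

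**Theorem 4.** $\;H(\lambda\mid\mu)=H(\mu\mid\lambda)\ge\log|\mathcal P|-O\big(n^{17/36}(\log n)^{5/2}\big)$.

Since $\log|\mathcal P|\asymp\sqrt n$, the rows and columns of the normalized tables have asymptotically maximal entropy on average.

To prove this, we encode $\lambda$ as a sequence of bits. We show that no bit can be predicted from the parts of $\mu$ exceeding $n^{4/9}$ and a slightly noisy copy of the preceding bits. We use the boson–fermion correspondence [MJD] and random restrictions of Boolean functions [OD]. Replacing a bit by a local average is an idea from hydrodynamic limits [GPV]. Bounding an odd operator by its anticommutator goes back at least to Bell [Be].

## 2. Proof of Theorem 4

Let $n$ be large, and put
$$L=\sqrt{6n}/\pi,\qquad M=\lceil L\log n\rceil,\qquad K=\lfloor n^{4/9}\rfloor,\qquad\tau=n^{-1/36}.$$
The Hardy–Ramanujan formula gives
$$|\mathcal P|\asymp\sqrt n\,p(n)\asymp n^{-1/2}e^{\pi^2L/3}.\tag{1}$$
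Let $\nu=\nu(\mu)$ consist of the parts of $\mu$ larger than $K$. In this section the indices $k,k'$ run over $1,\dots,K$.

### 2.1. Fermionic operators

Let $\mathcal F$ be the real vector space with orthonormal basis $v_S$, where $S\subset\mathbb Z$ differs from $\mathbb Z_{<0}$ in finitely many places. Put
$$a_x^*v_S=(-1)^{\#\{y\in S:\,y>x\}}v_{S\cup\{x\}}\quad(x\notin S),\qquad a_x^*v_S=0\quad(x\in S),$$
and let $a_x$ be the adjoint. These operators have norm $1$. With $\{X,Y\}=XY+YX$, they satisfy
$$\{a_x,a_y\}=\{a_x^*,a_y^*\}=0,\qquad\{a_x,a_y^*\}=\delta_{xy}.$$

Functions of $S$ act as diagonal operators. In particular $\xi_x=a_x^*a_x$ is the indicator of $x\in S$. A function that does not depend on $\xi_x$ commutes with $a_x$ and $a_x^*$.

Embed the ring $\Lambda=\bigoplus_m\Lambda_m$ of symmetric functions in $\mathcal F$ by identifying the Schur function $s_\lambda$ with $v_{S(\lambda)}$, where $S(\lambda)=\{\lambda_i-i:i\ge1\}$. The power sums satisfy $p_\mu=\sum_\lambda\chi^\lambda(\mu)s_\lambda$, and the vectors $\hat p_\mu=p_\mu/\sqrt{z_\mu}$ form a second orthonormal basis of $\Lambda$. The Murnaghan–Nakayama rule says that multiplication by $p_k$ is
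$$J_k=\sum_{y\in\mathbb Z}a_{y+k}^*a_y.$$

Assign the *weight* $t^y\in\mathbb Z[t^{\pm1}]$ to $a_y^*$ and the weight $-t^y$ to $a_y$, and add weights in products. Operators of different weights send $v_S$ to orthogonal vectors. Hence, if the operators $X_i$ have norm $O(1)$ and each weight occurs $O(1)$ times among them, then
$$\Big\|\sum_iX_iv_S\Big\|^2\ll\#\{i:X_iv_S\ne0\}.\tag{2}$$

Our operators $X=X_\nu$ may depend on $\nu$. Define
$$\langle X\rangle=\frac1{|\mathcal P|}\sum_{\mu\in\mathcal P}\big(X_{\nu(\mu)}\hat p_\mu,\hat p_\mu\big),\qquad\|X\|_2^2=\langle X^*X\rangle.$$
We use three immediate facts.

* We have $|\langle X^*Y\rangle|\le\|X\|_2\|Y\|_2$. Left multiplication by an operator of norm at most $1$ does not increase $\|\cdot\|_2$.
* If $X$ is a function of $\nu$ and $S$, then $\langle X\rangle=\mathbb E\,X(\nu,S(\lambda))$ for the random pair $(\lambda,\mu)$ of Theorem 4.
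* If $X$ does not depend on $\nu$, a change of orthonormal basis gives
$$\|X\|_2^2=\frac1{|\mathcal P|}\sum_{\lambda\in\mathcal P}\|Xs_\lambda\|^2.\tag{3}$$

### 2.2. The main estimate

Fix an integer $x$ with $|x|\le M$, and let $\Omega=\{-M,\dots,x-1\}$. For $A\subset\Omega$ put $\sigma_A=\prod_{y\in A}(2\xi_y-1)$.

**Proposition 5.** *For each $\nu$, let $g=g_\nu=\sum_{A\subset\Omega}\hat g(A)\sigma_A$ be a function with $|g|\le1$. Put $u=\sum_A(1-\tau)^{|A|}\hat g(A)\sigma_A$. Then*
$$\Big|\frac1K\sum_k\langle u(\xi_{x+k}-\xi_x)\rangle\Big|\ll n^{-1/36}\sqrt{\log n}.$$

*Proof.* The function $u$ is an average of translates of $g$, so $|u|\le1$. Put $b_k=a_x^*a_{x+k}$. The anticommutation relations give $[J_k,b_k]=\xi_{x+k}-\xi_x$. Therefore
$$u(\xi_{x+k}-\xi_x)=[J_k,ub_k]-[J_k,u]\,b_k.\tag{4}$$

**Step 1: the first term telescopes.** Let $\Pi_\nu$ be the orthogonal projection of $\Lambda$ onto $p_\nu\,\mathbb R[p_1,\dots,p_K]$. It preserves degree and commutes with $J_k$. The operator $ub_k$ lowers degree by $k$, so
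$$\operatorname{Tr}(\Pi_\nu J_kub_k\mid\Lambda_m)=\operatorname{Tr}(\Pi_\nu ub_kJ_k\mid\Lambda_{m-k}).$$
Let $P_k$ be the projection onto the degrees in $(n-k,n]$. Summing over $m\le n$, $\nu$ and $k$ gives
$$\sum_k\langle[J_k,ub_k]\rangle=-\langle uY\rangle=-\langle P_KuY\rangle,\qquad Y=\sum_kb_kJ_kP_k.$$
Note that $Y$ does not depend on $\nu$.

For $\lambda\in\mathcal P$, the vector $Ys_\lambda$ is a sum of terms $a_x^*a_{x+k}a_{y+k}^*a_ys_\lambda$. Those with $y=x$ have total norm at most $K$. For $y\ne x$ the weight is $t^x+t^{y+k}-t^y-t^{x+k}$. Its negative terms do not cancel, so it determines $(y,k)$ up to two choices.

A non-zero term requires $y\in S(\lambda)$ and $y+k\notin S(\lambda)$. The set $S(\lambda)$ contains at most $\sqrt n$ non-negative integers and omits at most $\sqrt n$ negative ones. So each $k$ contributes at most $2\sqrt n+k$ non-zero terms. By (2), $\|Ys_\lambda\|\ll K^{1/2}n^{1/4}$.

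Since $Y=YP_K$, formula (3) gives $\|Y\|_2\ll K^{1/2}n^{1/4}\|P_K\|_2$. By (1), $\|P_K\|_2^2\le Kp(n)/|\mathcal P|\ll Kn^{-1/2}$. Thus
$$\Big|\sum_k\langle[J_k,ub_k]\rangle\Big|\le\|P_K\|_2\|Y\|_2\ll K^{3/2}n^{-1/4}.\tag{5}$$

**Step 2: a random restriction.** For $y\ne z$, compare $u$ before and after moving an element of $S$ from $y$ to $z$. This gives
$$[a_z^*a_y,u]=2(D_{y,z}-D_{z,y})\,a_z^*a_y,\qquad D_{y,z}=\sum_{A\ni y,\ A\not\ni z}(1-\tau)^{|A|}\hat g(A)\sigma_{A\setminus\{y\}}.$$

Let $Q$ contain each integer of $[-2M,2M]$ independently with probability $\tau$, and put
$$c_y=\sum_{A:\ A\cap Q=\{y\}}\hat g(A)\sigma_{A\setminus\{y\}}.$$
This vanishes unless $y\in\Omega\cap Q$. For fixed $Q$ it depends only on $\nu$ and the bits in $\Omega\setminus Q$. When these are fixed, the $c_y$ are the degree-one Fourier coefficients of $g$ as a function of the remaining bits. Bessel's inequality gives
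$$\sum_yc_y^2\le1\quad\text{pointwise}.\tag{6}$$

If $y\in A$ and $z\in[-2M,2M]\setminus A$, the event that $A\cap Q=\{y\}$ and $z\in Q$ has probability $\tau^2(1-\tau)^{|A|-1}$. Hence
$$D_{y,z}=(1-\tau)\tau^{-2}\,\mathbb E_Q[c_y1_{z\in Q}].$$
Also $a_x^*$ commutes with each $c_y$, and with $a_z^*a_w$ whenever $w\ne x$. It follows that
$$\sum_k[J_k,u]\,b_k=\frac{2(1-\tau)}{\tau^2}\,\mathbb E_Q\big[a_x^*(R^+-R^-)\big],\tag{7}$$
where $R^\pm=\sum_{y\in\Omega\cap Q}c_yO_y^\pm$ and
$$O_y^+=\sum_{k:\ y+k\in Q}a_{y+k}^*a_ya_{x+k},\qquad O_y^-=\sum_{k:\ y-k\in Q}a_y^*a_{y-k}a_{x+k}.$$

The operators $O_y^\pm$ do not depend on $\nu$. They involve only sites in $Q\cup(x,\infty)$, so they and their adjoints commute with every $c_{y'}$.

**Step 3: anticommutation.** Fix $Q$ and a sign, and drop the superscript. We claim that for all $S$ and all $y,y'\in\Omega\cap Q$,
$$\|\{O_y^*,O_{y'}\}v_S\|^2\ll\begin{cases}K,&y\ne y',\\ K^2,&y=y'.\end{cases}\tag{8}$$

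Write $m_{y,k}$ for the $k$th monomial of $O_y$. Its weight is $\mp t^y+\gamma_{y,k}$, where $\gamma_{y,k}=\pm t^{y\pm k}-t^{x+k}$. Since $y<x$, the binomial $\gamma_{y,k}$ determines $(y,k)$.

For fixed $y,y'$, the weight of $\{m_{y,k}^*,m_{y',k'}\}$ determines $\gamma_{y',k'}-\gamma_{y,k}$. This difference is non-zero unless $(y,k)=(y',k')$. A non-zero difference arises from at most four pairs $(k,k')$. Indeed, its top exponent is one of $y\pm k$, $x+k$, $y'\pm k'$, $x+k'$. Each case determines one of $k,k'$, and the difference then determines the other.

If $y=y'$, the terms with $k=k'$ have total norm at most $2K$, and (2) handles the rest. If $y\ne y'$, recall that monomials of odd degree on disjoint sets of sites anticommute. The sets $\{y,y\pm k,x+k\}$ and $\{y',y'\pm k',x+k'\}$ meet for at most $8K$ pairs $(k,k')$. So (2) proves (8).

Now use $\langle RR^*\rangle\ge0$, Cauchy–Schwarz, (6), (3) and (8):
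$$\begin{aligned}\|R\|_2^2&\le\langle\{R^*,R\}\rangle=\sum_{y,y'}\big\langle c_yc_{y'}\{O_y^*,O_{y'}\}\big\rangle\\&\le\Big(\sum_{y,y'}\langle c_y^2c_{y'}^2\rangle\Big)^{1/2}\Big(\sum_{y,y'}\|\{O_y^*,O_{y'}\}\|_2^2\Big)^{1/2}\\&\ll(M^2K+MK^2)^{1/2}\ll MK^{1/2}.\end{aligned}$$

Since $|\langle a_x^*R\rangle|\le\|R\|_2$, equations (4), (5) and (7) show that the quantity in the proposition is
$$\ll K^{1/2}n^{-1/4}+\tau^{-2}M^{1/2}K^{-3/4}\ll n^{-1/36}\sqrt{\log n}.\qquad\square$$

### 2.3. From the main estimate to entropy

Put $f_x=(1+e^{(x+1/2)/L})^{-1}$. Let $\mathbb P_0$ be the law of a random set containing each $x\in\mathbb Z$ independently with probability $f_x$. The size $|\lambda|$ is the sum of $|x+\frac12|$ over the symmetric difference of $S(\lambda)$ and $\mathbb Z_{<0}$. So for $\lambda\in\mathcal P$,
$$\mathbb P_0(S(\lambda))=e^{-|\lambda|/L}\prod_{j\ge0}\big(1+e^{-(j+1/2)/L}\big)^{-2}\gg e^{-\pi^2L/3}.$$
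Here we used $n/L=\pi^2L/6$ and $\int_0^\infty\log(1+e^{-t})\,dt=\pi^2/12$.

By (1), the law of $S(\lambda)$ is at most $O(\sqrt n)\,\mathbb P_0$. Hoeffding's inequality under $\mathbb P_0$, together with $|f_{x+k}-f_x|\le K/L$, now gives
$$\mathbb E\Big|\frac1K\sum_k\xi_{x+k}-f_x\Big|\ll n^{-1/18}.\tag{9}$$

Let $H_2$ be the binary entropy function. Comparison with the integral $\int_{\mathbb R}H_2((1+e^t)^{-1})\,dt=\pi^2/3$ gives
$$\sum_{|x|\le M}H_2(f_x)=\frac{\pi^2L}3+O(1)\ge\log|\mathcal P|-O(1).\tag{10}$$

For $|x|\le M$, obtain $\eta_x$ by flipping $\xi_x$ independently with probability $\tau/2$. Put $\beta_x=\mathbb P(\xi_x=1\mid\nu,\eta_{<x})$, and define $g_\nu(\eta_{<x})=\operatorname{sgn}(\beta_x-f_x)$. Averaging $g_\nu(\eta_{<x})$ over the flips gives exactly the function $u$ of Proposition 5. By that proposition and (9),
$$\mathbb E|\beta_x-f_x|=\mathbb E\big[g_\nu(\eta_{<x})(\xi_x-f_x)\big]=\langle u(\xi_x-f_x)\rangle\ll n^{-1/36}\sqrt{\log n}.$$

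The function $H_2$ is concave and satisfies $|H_2(a)-H_2(b)|\le H_2(|a-b|)$. An independent flip cannot decrease entropy. Therefore
$$H(\eta_x\mid\nu,\eta_{<x})\ge\mathbb E\,H_2(\beta_x)\ge H_2(f_x)-O\big(n^{-1/36}(\log n)^{3/2}\big).$$
The chain rule and (10) yield
$$H(\eta\mid\nu)\ge\log|\mathcal P|-O\big(n^{17/36}(\log n)^{5/2}\big).$$

Finally,
$$H(\lambda\mid\mu)\ge H(\lambda\mid\nu)-H(\mu\mid\nu)\ge H(\eta\mid\nu)-(2M+1)H_2(\tau/2)-K\log(n+1).$$
The last two terms are absorbed by the error. The equality $H(\lambda\mid\mu)=H(\mu\mid\lambda)$ holds because both marginals are uniform. This proves Theorem 4. $\square$

## 3. Proof of Theorem 1

We must pass from partitions of size at most $n$ to partitions of size exactly $n$.

Let $\operatorname{col}(\mu)$ and $\operatorname{row}(\lambda)$ count the non-zero entries in column $\mu$ and row $\lambda$ of the relevant table. Put $\Delta=\frac12n^{17/36+\varepsilon}$. Call a row or column indexed by $\mathcal P$ *poor* if it has fewer than $|\mathcal P|e^{-\Delta}$ non-zero entries.

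Entropy is at most the logarithm of the size of the support. By Theorem 4, the non-negative quantities $\log(|\mathcal P|/\operatorname{col}(\mu))$ and $\log(|\mathcal P|/\operatorname{row}(\lambda))$ therefore have mean $o(\Delta)$. By Markov's inequality and (1), only $o(\sqrt n\,p(n))$ rows and columns are poor.

**Columns.** Let $\mu\vdash n$, and let $\mu\setminus j$ be obtained by deleting one part $j$. Write $\perp$ for the adjoint of multiplication. Then $p_j^\perp p_\mu$ is a non-zero multiple of $p_{\mu\setminus j}$, and each $p_j^\perp s_\lambda$ involves at most $n$ Schur functions. So
$$\operatorname{col}(\mu\setminus j)\le n\operatorname{col}(\mu).$$

Thus, if $\operatorname{col}(\mu)<p(n)e^{-2\Delta}$, every $\mu\setminus j$ is poor. The map $(\mu,j)\mapsto\mu\setminus j$ is injective, and almost every $\mu\vdash n$ has $\gg\sqrt n$ distinct part sizes [GS]. Hence there are only $o(p(n))$ such $\mu$.

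**Rows.** Put $B=\lceil\sqrt n\log^2n\rceil$. Almost every $\lambda\vdash n$ satisfies $\lambda_1+\ell(\lambda)\le B$ [EL]. For such $\lambda$ and $0\le j\le\lambda_1-\lambda_2$, let $\lambda^{(j)}=(\lambda_1-j,\lambda_2,\dots)$. Pieri's rule and Bernstein's formula [M1, I.5, Example 29] give
$$s_{\lambda^{(j)}}=\sum_{0\le i<\ell(\lambda)}(-1)^i\,h_{\lambda_1-j+i}\,e_i^\perp\,h_{\lambda_1}^\perp s_\lambda.$$

Each of the three operators multiplies the number of power-sum monomials by at most $p(B)$. So, for large $n$,
$$\operatorname{row}(\lambda^{(j)})\le B\,p(B)^3\operatorname{row}(\lambda)\le e^\Delta\operatorname{row}(\lambda).$$

If $\operatorname{row}(\lambda)<p(n)e^{-2\Delta}$, every $\lambda^{(j)}$ is therefore poor. The map $(\lambda,j)\mapsto\lambda^{(j)}$ is injective. For fixed $\delta>0$, the proportion of $\lambda\vdash n$ with $\lambda_1-\lambda_2<\delta\sqrt n$ is
$$1-p(n-\lceil\delta\sqrt n\rceil)/p(n)=O(\delta)+o(1).$$
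Thus the proportion of exceptional rows is $O(\delta)+o(1)/\delta$. Let $n\to\infty$ and then $\delta\to0$.

**Total counts.** At least half of the classes of $S_n$ are even, and $k(A_n)\le2p(n)$. Each irreducible character of $A_n$ lies under at most two irreducible characters of $S_n$. So an even column $\mu$ yields at least $\operatorname{col}(\mu)/2$ non-zero entries for $A_n$. The column statement with $\varepsilon/2$ now gives both bounds on $\Sigma$. $\square$

## 4. Groups of Lie type: the upper bound

Two random permutations of $n$ letters are conjugate with probability of order $n^{-2}$ (see [BBW]). We show that a non-zero character value forces two cycle types to agree up to a small error, and that this error costs only a constant factor.

The upper bound is trivial in bounded rank, so let $r$ be large. Then $G=\tilde G/Z$, where $\tilde G=\mathbf G^F$, the group $\mathbf G$ is simply connected of classical type over $\mathbb F_q$, and $Z=Z(\tilde G)$. The order $d=|Z|$ is at most $r+1$ in type A and at most $4$ otherwise.

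The group $G$ is normal of index $d$ in $G_{\rm ad}=\mathbf G_{\rm ad}^F$. Let $\mathbf H$ be the simply connected group dual to $\mathbf G_{\rm ad}$, and let $\pi:\mathbf H\to\mathbf G^*$ be the natural isogeny.

We use the following standard facts; see [DM, Chapters 12–13] and [GM, Chapters 2–4].

**(L1)** Centralizers of semisimple elements in $\mathbf G$ and $\mathbf H$ are connected, and $\tilde G$ has $q^r$ semisimple classes. The set $\operatorname{Irr}(G_{\rm ad})$ is partitioned into series $\mathcal E(t)$ indexed by the semisimple classes of $\mathbf H^F$. Each $\mathcal E(t)$ is in bijection with the unipotent characters of $C_{\mathbf H}(t)^F$. Twisting by the $d$ characters of $G_{\rm ad}/G$ multiplies $t$ by the $d$ elements of $Z(\mathbf H)^F$. A character of $G$ lying under $\mathcal E(t)$, viewed on $\tilde G$, belongs to the geometric series of $\pi(t)$.

**(L2)** Let $g\in\tilde G$ have semisimple part $s$, and let $\mathbf L\supset C_{\mathbf G}(s)$ be an $F$-stable Levi subgroup. Then $\chi(g)={}^*R_{\mathbf L}^{\mathbf G}\chi(g)$. If $\chi$ is irreducible and ${}^*R_{\mathbf L}^{\mathbf G}\chi\ne0$, the geometric class labelling $\chi$ meets $\mathbf L^{*F}$.

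**(L3)** There is a function $f(a)=e^{o(a)}$, with $f\ge1$, that bounds the numbers of unipotent classes and unipotent characters of every finite simply connected group of type $A_{a-1}$, $B_a$, $C_a$ or $D_a$. See also [LM].

**(L4)** Let $\mathbf T$ be an $F$-stable maximal torus of $\mathbf G$, and put $T=\mathbf T^F$ and $W_T=N_{\tilde G}(\mathbf T)/T$. If $\theta\in\operatorname{Irr}(T)$ has trivial stabilizer in $W_T$, then one of $\pm R_{\mathbf T}^{\mathbf G}\theta$ is irreducible. It has central character $\theta|_Z$ and determines $\theta$ up to $W_T$. Its value at a regular $s\in T$ is $\pm\sum_{w\in W_T}\theta(s^w)$.

### 4.1. Spectra

Let $e_1,\dots,e_n$ be the standard coordinates on a maximal torus of $\mathbf G$ or $\mathbf H$. Define the *spectrum* of a semisimple element $s$ to be the following multiset $\{y_1,\dots,y_n\}$.

* In type A, take $n=r+1$, $y_i=e_i(s)$ and $\Phi(y)=y^{\epsilon q}$. Here $\epsilon=1$ for linear groups and $\epsilon=-1$ for unitary groups.
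* In types B, C and D, take $n=r$, $y_i=e_i(s)+e_i(s)^{-1}$, $\Phi(y)=y^q$ and $\epsilon=1$.

On the coordinates of an $F$-stable torus, $F$ acts as $q$ times a signed permutation. So the torus has an associated permutation $\sigma$ such that $y_{\sigma(i)}=\Phi(y_i)$ for its $F$-fixed elements. In particular, their spectra are $\Phi$-stable.

A spectrum belongs to at most four semisimple classes. Indeed, it determines $(e_i(s))$ up to at most two Weyl group orbits, and this tuple determines $s$ up to two choices. The spectrum of a class of $\tilde G$ means that of its semisimple part. The spectrum of a character in $\mathcal E(t)$ means that of $t$.

Call a $\Phi$-orbit in a multiset *simple* if it has multiplicity one and, in types B, C and D, is not $\{2\}$ or $\{-2\}$. The sizes of the simple orbits form a partition, which we call the *simple type*.

Call a spectrum *symmetric* if it is invariant under a scalar $\zeta\ne1$, where only $\zeta=-1$ is allowed outside type A. For a partition $\rho$, put
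$$\omega(\rho)=z_\rho^{-1}\prod_i(1+2^{-\rho_i}).$$

**Lemma 6.** *Among the classes of $\tilde G$, and among the irreducible characters of $G_{\rm ad}$, there are $O(q^r2^{-m/4}\omega(\rho))$ of simple type $\rho\vdash n-m$, and $O(q^{3n/5})$ with symmetric spectrum.*

*Proof.* For a $\Phi$-stable multiset $Y$, let $w(Y)=\prod f(a_O)$. The product is over the non-simple orbits $O$ in $Y$, and $a_O$ is the multiplicity of $O$.

A value of multiplicity $a$ contributes a subsystem of type $A_{a-1}$ to the roots of the centralizer. The exceptions are the values $\pm2$ outside type A, which contribute $B_a$, $C_a$ or $D_a$. Passing to the simply connected cover of the derived group preserves the number of unipotent characters and cannot decrease the number of unipotent classes. By Jordan decomposition, (L1) and (L3), at most $4w(Y)$ classes or characters have spectrum $Y$.

There are at most $q^b+1$ orbits of size $b$. Summing over all finite $\Phi$-stable multisets with no simple orbit gives
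$$\sum_Yw(Y)^{10}q^{-2|Y|/3}\ll\prod_{b\ge1}\Big(1+\sum_{a\ge2}f(a)^{10}q^{-2ab/3}\Big)^{q^b+1}\ll1.\tag{11}$$
Here the orbits $\{\pm2\}$ contribute a bounded factor, and the inner sum is $O(q^{-4b/3})$. So the sum of $w$ over the possible non-simple parts of size $m$ is $O(q^{2m/3})$.

Each simple part of type $\rho$ arises from $z_\rho$ tuples $(y_i)$ with $\Phi^{\rho_i}(y_i)=y_i$. Hence there are at most $q^{n-m}\omega(\rho)$ simple parts. In type A with $\rho\ne\emptyset$, the determinant condition saves a factor $q-\epsilon\ge q/2$, because norm maps are surjective. If $\rho=\emptyset$, use $q^{2n/3}\le q^{r-n/4}$. This proves the first bound.

There are $O(q^{n/2})$ symmetric spectra. In type A, a spectrum invariant under a scalar of order $e$ is determined by a $\Phi$-stable multiset of $n/e$ values of $y^e$, and there are at most $2q^{n/e}$ of these. In the other types, $\prod(X-y_i)\in\mathbb F_q[X]$ is even or odd. By (11), every spectrum has $w\ll q^{n/15}$, which gives the second bound. $\square$

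**Lemma 7.** *We have $\omega(\kappa\cup\alpha)\le\omega(\kappa)\omega(\alpha)$ and $\sum_{\alpha\vdash j}\omega(\alpha)\le2$. For integers $j,B\ge0$,*
$$\sum_{\kappa\vdash j,\ \kappa_1\le j-B}\omega(\kappa)^2\ll\frac1{(B+1)(j+1)^2}.$$

*Proof.* The first claim follows from $z_{\kappa\cup\alpha}\ge z_\kappa z_\alpha$. The second follows from
$$\sum_\alpha\omega(\alpha)X^{|\alpha|}=(1-X)^{-1}(1-X/2)^{-1}.$$

For $j\ge1$, the last sum in the lemma is at most
$$\sum_{l\ge1}\frac{3^l}{l!}\sum_{\substack{b_1+\dots+b_l=j\\1\le b_i\le j-B}}\ \prod_ib_i^{-2}.$$
A largest $b_i$ is at least $j/l$ and is determined by the others. If $B\ge1$, another $b_i$ is at least $B/l$. So the inner sum is $O(l^5\zeta(2)^lj^{-2}(B+1)^{-1})$, and the sum over $l$ converges. $\square$

In particular $k(\tilde G)\asymp q^r$.

### 4.2. A vanishing criterion

**Lemma 8.** *Let $\chi\in\operatorname{Irr}(G)$ lie under $\mathcal E(t)$, where $t$ has non-symmetric spectrum and simple type $\rho'\vdash n-m'$. Let $g\in\tilde G$ have simple type $\rho\vdash n-m$. If $\chi(g)\ne0$, then $\rho$ and $\rho'$ have a common sub-multiset $\kappa$ of parts with $|\kappa|\ge n-m-m'$.*

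*Proof.* Put the semisimple part $s$ of $g$ in an $F$-stable maximal torus $\mathbf T$, with permutation $\sigma$. Let $I$ be the set of the $m$ indices $i$ for which $y_i$ is not in a simple orbit. Then $I$ is $\sigma$-stable, and $\sigma$ has cycle type $\rho$ outside $I$.

The roots involving only the $e_i$ with $i\in I$ define an $F$-stable Levi subgroup $\mathbf L\supset\mathbf T$. They include every root that is trivial on $s$, so $C_{\mathbf G}(s)\subset\mathbf L$.

By (L1) and (L2), some $\mathbf H$-conjugate $t'$ of $t$ satisfies $\pi(t')\in\mathbf L^{*F}$. Thus $F(t')=zt'$ with $z$ central. Both $t'$ and $zt'$ are conjugate to $t$. As the spectrum is not symmetric, $e_i(z)=1$ for all $i$.

Choose an $F$-stable maximal torus of $\pi^{-1}(\mathbf L^*)$ containing $t'$, and let $\sigma'$ be its permutation. The Weyl group of $\mathbf L$ fixes every coordinate outside $I$. So, in suitable coordinates, $\sigma'$ preserves $I$ and has cycle type $\rho$ outside $I$.

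Since $e_i(z)=1$, the spectrum of $t'$ satisfies $y'_{\sigma'(i)}=\Phi(y'_i)$. Hence $\sigma'$ has cycle type $\rho'$ outside a stable set $I'$ of size $m'$. Take $\kappa$ to be its cycle type outside $I\cup I'$. $\square$

### 4.3. Counting

Consider pairs consisting of a class of $\tilde G$ and an irreducible character of $G_{\rm ad}$, both with non-symmetric spectrum. Let $\tilde N$ count the pairs for which some constituent of the character's restriction to $G$ is non-zero on the class. Lemmas 6–8 give
$$\tilde N\ll q^{2r}\sum_{m,m'\ge0}2^{-(m+m')/4}\sum_{n-m-m'\le|\kappa|\le n}\omega(\kappa)^2.\tag{12}$$
By Lemma 7 with $B=0$, the inner sum is $O((m+m'+1)^2n^{-2})$. Thus $\tilde N\ll q^{2r}n^{-2}$.

The classes and characters of $G$ arising from symmetric spectra number $O(nq^{3n/5})$. In type A, a non-symmetric spectrum has $d$ distinct central translates. So every remaining class of $G$ has exactly $d$ lifts to $\tilde G$. By Clifford theory, every remaining character has exactly $d$ extensions to $G_{\rm ad}$. Hence, in type A,
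$$N(G)=\frac{\tilde N}{d^2}+O(nq^{r+3n/5}),\qquad k(G)=\frac{k(\tilde G)}d+O(q^{3n/5}).\tag{13}$$

In the other types, $N(G)\le4\tilde N+O(nq^{r+3n/5})$ and $k(G)\asymp k(\tilde G)$. In all cases,
$$N(G)\ll\frac{q^{2r}}{d^2r^2},\qquad k(G)\asymp\frac{q^r}d.$$
This proves the upper bound in Theorem 2.

## 5. Groups of Lie type: the lower bound and the asymptotic formula

### 5.1. Large rank

We use the following fact.

**(\*)** Let $\ell$ be prime. A non-empty sum of fewer than $\ell$ roots of unity whose $\ell$-parts are distinct is non-zero.

Indeed, the $\ell^a$th cyclotomic polynomial remains irreducible over cyclotomic fields of conductor prime to $\ell$. Each of its non-zero multiples of degree less than $\ell^a$ has at least $\ell$ terms.

Choose a torus and an integer $h$ as follows.

| Type | Cycle type | Order of $T$ | $h$ |
|---|---|---|---|
| $A$, ${}^2A$ | one $n$-cycle | $(q^n-\epsilon^n)/(q-\epsilon)$ | $n$ |
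| $B$, $C$, ${}^2D$ | one negative $n$-cycle | $q^n+1$ | $2n$ |
| split $D$ | negative cycles of lengths $n-1$ and $1$ | $(q^{n-1}+1)(q+1)$ | $2n-2$ |

By Zsigmondy's theorem, there is a prime $\ell$ modulo which $\epsilon q$ has order $h$. In the unitary case, ask for $q$ to have order $2n$, $n/2$ or $n$, according as $n$ is odd, $2$ modulo $4$, or divisible by $4$. We have $\ell>h\ge d$.

The Sylow $\ell$-subgroup $P$ of $T$ is non-trivial, and a coordinate on the long cycle embeds it in $\overline{\mathbb F}_q^\times$. If an element of $P$ has coordinate $x\ne1$, its eigenvalues along the long cycle are the $h$ distinct numbers $x^{(\epsilon q)^i}$. So it is regular.

The group $W_T$ acts faithfully on the coordinates of the long cycle, through powers of that signed cycle. It therefore acts on $P$ by the exponents $(\epsilon q)^{i(w)}$, where the $i(w)$ are distinct modulo $h$. In particular $|W_T|\le h$.

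Let $A=T/Z$. At least $(1-1/\ell)^2|A|^2$ pairs $(s,\theta)\in A\times\operatorname{Irr}(A)$ satisfy $\theta(s_\ell)\ne1$, where $s_\ell$ is the $\ell$-part of $s$. For such a pair, the lifts of $s$ are regular and the numbers $\theta(s_\ell^w)$ are distinct. So $\theta$ has trivial stabilizer. By (L4) and (\*), the pair gives a non-zero entry in the table of $G$.

An element conjugating one regular element of $T$ to another normalizes $\mathbf T$. Together with (L4), this shows that each entry arises from at most $h^2$ pairs. Since $|T|\ge q^r/2$, we obtain $N(G)\gg q^{2r}/(d^2r^2)$, as required.

### 5.2. Bounded rank

We may discard finitely many groups, so assume that $q$ is large. We include the exceptional types, where (L4) still holds, with the usual irrational $q$ for Suzuki and Ree groups.

Take any $F$-stable maximal torus. On its character lattice $X$ and cocharacter lattice $Y$, the map $F$ acts as $q$ times an isometry. Hence $|T|\asymp q^r$, and a non-zero lattice vector of bounded length has order $\gg q$ in
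$$\operatorname{Irr}(T)\cong X/(F-1)X\qquad\text{or}\qquad T\cong Y/(F-1)Y.$$
Apply this to the roots, and to a non-zero vector $(w-1)y$ for each $w\ne1$. All but a proportion $O(1/q)$ of the elements of $T$ are then regular, and all but a proportion $O(1/q)$ of its characters have trivial stabilizer.

Again put $A=T/Z$. For each $s\in T$, orthogonality gives
$$\sum_{\theta\in\operatorname{Irr}(A)}\Big|\sum_{w\in W_T}\theta(s^w)\Big|^2\ge|A|.$$
The inner sum is bounded, so it is non-zero for $\gg|A|$ characters $\theta$. By (L4), $N(G)\gg q^{2r}$. Also $k(G)\ll q^r$ by [FG, Theorem 1.1]. This completes the lower bound.

### 5.3. The groups $\mathrm{PSL}_n(q)$

Fix an integer $B\ge1$ and let $n\to\infty$. Call a class–character pair *aligned* if, for some $j\le2B$, both spectra contain an orbit of size $n-j$.

The pairs that are not aligned contribute $O(q^{2r}n^{-2}B^{-1})$ to $\tilde N$. For the terms of (12) with $m+m'>B$, this follows from the exponential factor. In the remaining terms we have $\kappa_1<n-2B\le|\kappa|-B$, so Lemma 7 applies.

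Now fix $j\le2B$ and put $b=n-j>j$. The classes whose spectrum contains an orbit of size $b$ are represented by the elements
$$(x,g')\in\mathrm{GL}_1(q^b)\times\mathrm{GL}_j(q)$$
of determinant $1$ with $x$ of degree $b$ over $\mathbb F_q$. These classes do not split in $\mathrm{SL}_n(q)$, because the determinant is surjective on their centralizers.

The corresponding characters are, up to sign, the Lusztig inductions of $\theta\otimes\chi'$ with trivial central character. Here $\chi'\in\operatorname{Irr}(\mathrm{GL}_j(q))$, and $\theta$ has $b$ distinct Frobenius conjugates. The class and the character determine the class of $g'$ and the character $\chi'$. They determine $x$ and $\theta$ up to Frobenius conjugacy. By Green's character formula [Gr], the entry is
$$\pm\chi'(g')\sum_{i=0}^{b-1}\theta(x^{q^i}).$$

For fixed $g'$ and $\chi'$, the determinant and central character conditions confine each of $x$ and $\theta$ to a coset of a subgroup of order $(q^b-1)/(q-1)$. Let $\ell>b$ be a prime modulo which $q$ has order $b$. On these cosets the $\ell$-parts of $x$ and $\theta$ are uniformly distributed.

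So a proportion $1-O(1/n)$ of the pairs satisfy $\theta(x_\ell)\ne1$. This condition implies both degree conditions. By (\*), it also makes the displayed sum non-zero.

Symmetric spectra are negligible by Lemma 6. Hence, uniformly in $q$,
$$\tilde N=\frac{q^{2n}}{(q-1)^2n^2}\Big(\sum_{j\le2B}\frac{N(\mathrm{GL}_j(q))}{q^{2j}}+O(1/B)+o(1)\Big).$$
Macdonald's formulas [M2] give $k(\mathrm{SL}_n(q))=(1+o(1))\,q^n/(q-1)$, uniformly in $q$. By (13),
$$n^2\,\Sigma(\mathrm{PSL}_n(q))=\sum_{j\le2B}\frac{N(\mathrm{GL}_j(q))}{q^{2j}}+O(1/B)+o(1).$$

Comparing two values of $B$ and letting $n\to\infty$ shows that the tail of the series is $O(1/B)$, uniformly in $q$. Letting $B\to\infty$ completes the proof of Theorem 2. $\square$
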